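\documentclass{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{conjecture}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\V}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}\newcommand{\bL}{\mathbf L}\newcommand{\bN}{\mathbf N}
\newcommand{\mm}{\underline m}\newcommand{\hh}{\underline h}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
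\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Alt}{Alt}\DeclareMathOperator{\Sym}{Sym}

\title{Short Geodesics of Arithmetic Orbifolds: Signatures, Galois Groups and Sharp Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each semisimple Lie group, we prove that uniform discreteness of its cocompact arithmetic lattices is equivalent to an explicit finite list of cases of Lehmer's conjecture. We also prove uniform discreteness unconditionally for all lattices whose trace field, of degree \(d\), has a Galois group involving no alternating group of degree greater than \(d/(\log 3d)^{36}\). The same argument proves Lehmer's conjecture for numbers expressible by radicals. Finally, we bound the rank of the length spectrum below \(d^{1-1/n}\), up to logarithms, and construct lattices with \(n\) independent geodesics at that scale.
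\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let \(G\) be a connected semisimple Lie group with trivial center and no compact factors, and let \(X\) be its symmetric space. This paper concerns short closed geodesics in \(\Gamma\backslash X\), where \(\Gamma\subset G\) is an irreducible arithmetic lattice. Such lattices exist only if all simple factors of the complexification of \(G\) have the same root system \(\Phi\), and we assume this throughout. We write \(r_1\) for the number of absolutely simple factors of \(G\), and \(r_2\) for the number of complex ones. The motivating problem goes back to \cite[IX.4.21]{Margulis}.

\begin{conjecture}[Margulis]
Some neighborhood of the identity in \(G\) contains no element of infinite order of any irreducible cocompact arithmetic lattice.
\end{conjecture}

The conjecture is insensitive to finite centers and compact factors \cite[\S3.2]{PT}. Its Diophantine counterpart concerns the logarithmic Mahler measure \(\mm\). An algebraic integer has \emph{signature} \((s,t)\) if exactly \(s\) real conjugates and \(2t\) non-real conjugates have absolute value greater than \(1\). For \((s,t)\neq(0,0)\), the following is a special case of Lehmer's conjecture.

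\begin{conjecture}[\(\mathrm L(s,t)\)]
The function \(\mm\) is bounded away from \(0\) on the algebraic integers of signature \((s,t)\).
\end{conjecture}

The statement \(\mathrm L(1,0)\) amounts to the \emph{Salem conjecture}, that Salem numbers do not accumulate at \(1\), and \(\mathrm L(0,1)\) to the \emph{complex Salem conjecture}.\footnote{A proof of Lehmer's conjecture is announced in \cite{VG}. The recent literature, for example \cite{CGL}, treats the problem as open, and so do we.} They are equivalent to Margulis' conjecture for \(\SL_2(\R)\) and \(\SL_2(\C)\) respectively; see \cite{NR,Sury} and \cite[\S2]{PT}. Pham and Thilmany \cite{PT} deduced each \(\mathrm L(s,t)\) from Margulis' conjecture for a suitable product of copies of one real group and of its complexification. The best result in the opposite direction is the following.

\begin{theorem}[Fr\k{a}czyk--Pham {\cite[Theorem B]{FP}}]\label{FP}
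Margulis' conjecture holds for \(G\) if \(\mathrm L(s,t)\) holds whenever \(t\le r_2\) and \(1\le s+2t\le r_1+2r_2\).
\end{theorem}

For absolutely simple \(G\), this makes Margulis' conjecture equivalent to the Salem conjecture \cite[Theorem A]{FP}. Our first result is an equivalence for every \(G\). The answer depends on the real forms of the factors, but only through two families of pairs:
\begin{equation}\label{pairs}
\big\{\SU(2n-1,1),\ \SL_n(\mathbb H)\big\}\quad(n\ge2),\qquad
\big\{\SO(2n-1,1),\ \SO^*(2n)\big\}\quad(n\ge5).
\end{equation}
If \(\Phi\) is the type of one of these pairs, let \(p\) and \(q\) count the factors of \(G\) locally isomorphic to its two members, and put \(\rho=r_1-\min(p,q)\). For all other types put \(\rho=r_1\). Let \(\Sigma(G)\) be the set of signatures \((s,t)\ne(0,0)\) such that
\begin{equation}\label{Sigma}
\big(t=r_2\ \text{ and }\ s\le\rho\big)\qquad\text{or}\qquad
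\big(2t\le r_2\ \text{ and }\ 2s+4t\le\rho+2r_2\big).
\end{equation}

\begin{theoremA}\label{A}
Margulis' conjecture holds for \(G\) if and only if \(\mathrm L(s,t)\) holds for all \((s,t)\in\Sigma(G)\).
\end{theoremA}

The set \(\Sigma(G)\) is contained in the set of Theorem~\ref{FP}, properly so whenever \(r_2\geq1\) or \(\rho<r_1\). For a complex simple group, \(\Sigma(G)=\{(0,1),(1,0)\}\), and \(\mathrm L(0,1)\) implies \(\mathrm L(1,0)\) by passing from \(\tau>1\) to \(\sqrt{-\tau}\). Hence \emph{Margulis' conjecture for any complex simple group is equivalent to the complex Salem conjecture}, whereas Theorem~\ref{FP} also requires \(\mathrm L(2,0)\). Similarly, the Salem conjecture alone settles \(\SO(5,1)\times\SU(3,1)\), while the conjecture for \(\SO(5,1)\times\SO(5,1)\) implies \(\mathrm L(2,0)\).

We do not prove any of the conjectures \(\mathrm L(s,t)\). We can, however, dispense with them unless the Galois group of the trace field is very large. For a finite group \(H\), let \(a(H)\) be the largest \(a\) such that \(\Alt(a)\) is a subquotient of \(H\). For a number field \(k\), let \(a(k)\) be this invariant for the Galois group over \(\Q\) of the normal closure of \(k\). Put
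\[
\delta(x)=\left(\frac{\log\log x'}{\log x'}\right)^3,\qquad x'=\max(x,16),
\]
and write \(\ell(\gamma)\) for the translation length of a semisimple element \(\gamma\).

\begin{theoremA}\label{B}
There is \(c=c(G)>0\) with the following property. If \(\Gamma\subset G\) is an irreducible arithmetic lattice whose trace field \(k\) has degree \(d\), then every semisimple \(\gamma\in\Gamma\) of infinite order satisfies
\[
\ell(\gamma)\ \ge\ c\,\max\left\{\Big(\frac d{a(k)}\Big)^{1/2}(\log 3d)^{-18},\ \ \delta\big(a(k)\big)\right\}.
\]
In particular, Margulis' conjecture holds for the family of all lattices with \(a(k)\le d/(\log3d)^{36}\).
\end{theoremA}

The general bound previously available is \(\ell(\gamma)\gg\delta(d)\), which comes from Dobrowolski's theorem \cite{Dob}; see for instance \cite[\S2]{FHR}. It tends to \(0\) as \(d\) grows. For trace fields with solvable Galois group we have \(a(k)\le4\), so Theorem~\ref{B} shows that the systole tends to infinity, at least as fast as \(d^{1/2-o(1)}\). The underlying estimate requires no hypothesis on the signature.

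\begin{theoremA}\label{C}
There is an absolute constant \(c>0\) such that
\[
\mm(\alpha)\ge c\,\delta\big(a(\Q(\alpha))\big)
\]
for every nonzero algebraic number \(\alpha\) which is not a root of unity. In particular, Lehmer's conjecture holds for all numbers expressible by radicals.
\end{theoremA}

Thus the degree in Dobrowolski's bound may be replaced by the degree of the largest alternating subquotient of the Galois group. The closest earlier result we know is that of Amoroso and David \cite{AD}, who proved Lehmer's conjecture when the order of the Galois group is polynomially bounded in the degree; see also \cite{AM,AD2}. Solvable transitive groups can have exponential order. Our proofs of Theorems~\ref{B} and~\ref{C} use the classification of finite simple groups.

We turn to the length spectrum. Fr\k{a}czyk and Pham \cite[\S5]{FP} showed that below \(d^{1/2-o(1)}\) the squares of the lengths are rational multiples of one another, and that each element in this range generates a torus of dimension at most one. This is the case \(n=2\) of the next statement.

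\begin{theoremA}\label{D}
For every \(n\ge2\) there is \(c=c(G,n)>0\) with the following property. Let \(\Gamma\subset G\) be an irreducible arithmetic lattice with trace field of degree \(d\), and consider the semisimple \(\gamma\in\Gamma\) with
\[
\ell(\gamma)<c\,d^{1-1/n}(\log3d)^{-n(n+1)^2}.
\]
\begin{enumerate}
\item The eigenvalues of all the \(\Ad\gamma\) together generate a group of rank less than \(n\). In particular, the Zariski closure of each \(\langle\gamma\rangle\) has dimension less than \(n\).
\item The numbers \(\ell(\gamma)^2\) span a \(\Q\)-vector space of dimension at most \((n-1)\min(n-1,r_1+r_2)\). For simple \(G\) the bound is \(n-1\).
\end{enumerate}
\end{theoremA}

Part (1) is the argument of \cite{FP} run in \(n\) variables. Only boundedly many conjugates of an eigenvalue lie off the unit circle, so one might expect a larger exponent to be possible. Our last result rules this out.

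\begin{theoremA}\label{E}
Let \(G\) be simple, real or complex, and let \(n\ge2\). There are cocompact arithmetic lattices in \(G\), with trace fields of arbitrarily large degree \(d\), containing elements \(\gamma_1,\dots,\gamma_n\) such that
\[
\ell(\gamma_i)=c(G)\log\tau_i\le C(G,n)\,d^{1-1/n}.
\]
Here \(\tau_1,\dots,\tau_n\) are multiplicatively independent Salem numbers, and \(\tau_i^2\) is an eigenvalue of \(\Ad\gamma_i\). In \(\PSp_{2n}(\R)\) there are also cocompact arithmetic lattices with \(d\) arbitrarily large in which a single element of length \(O_n(d^{1-1/n})\) generates a group with Zariski closure of dimension \(n\).
\end{theoremA}

So the exponent \(1-1/n\) in Theorem~\ref{D}(1) is optimal for every \(n\) and every simple \(G\). By the Gelfond--Schneider theorem, \(\ell(\gamma_1)^2/\ell(\gamma_2)^2\) is irrational, so the exponent \(1/2\) in the theorem of \cite{FP} on squares of lengths is optimal too. We do not claim optimality in Theorem~\ref{D}(2) for \(n\ge3\), since we do not know that the \((\log\tau_i)^2\) are linearly independent.

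\subsection{Some ideas of the proofs}
As in \cite{FP}, the Diophantine input is the higher-dimensional Dobrowolski theorem of Amoroso and David, which forces a short element to generate a torus of dimension one. For Theorem~\ref{A} we determine at which places such a torus can split, using Satake diagrams, and realize every possibility by Galois cohomology.

For Theorems~\ref{B} and~\ref{C} we apply the same height bound to several conjugates of one number, an idea from \cite{AD,AM}. The new ingredient is Lemma~\ref{group}. It says that a primitive permutation group without a large alternating subquotient always provides many independent conjugates in a field of small degree.

For Theorem~\ref{E} we use a curve built from Chebyshev polynomials, and a function on it with all zeros but one in the cube \((-2,2)^n\). The remaining zero carries all of the height.

\subsection{Notations}
Number fields lie in \(\Qb\subset\C\). The absolute logarithmic Weil height is \(\hh\), so that \(\mm(\alpha)=[\Q(\alpha):\Q]\,\hh(\alpha)\). Constants implied by \(\ll\) depend only on \(G\) and \(n\) when these occur in the statement, and are absolute otherwise.

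\section{Algebraic Preliminaries}

We fix the description of arithmetic lattices and collect the height bounds used below.

\subsection{Arithmetic lattices}
An irreducible arithmetic lattice \(\Gamma\subset G\) comes from a number field \(k\), its \emph{trace field}, and an absolutely simple adjoint \(k\)-group \(\bG\) of type \(\Phi\); see \cite{Margulis,PR}. If \(V_0\) is the set of archimedean places where \(\bG(k_v)\) is noncompact, then \(G\simeq\prod_{v\in V_0}\bG(k_v)^\circ\). The group \(\Gamma\) lies in \(\bG(k)\) and is commensurable with the stabilizer of an \(\mathcal O_k\)-lattice in the Lie algebra. Conversely, all such data define irreducible arithmetic lattices, which are cocompact if some archimedean place is compact. Elements of cocompact lattices are semisimple.

The set \(V_0\) consists of \(r_1\) real places and all the \(r_2\) complex places of \(k\). We put \(d=[k:\Q]\). If \(\gamma\in\Gamma\) lies in a maximal \(k\)-torus \(\bT\), then for the Killing metric
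\begin{equation}\label{length}
\ell(\gamma)^2=\sum_{v\in V_0}[k_v:\R]\sum_{\chi\in\Phi(\bG,\bT)}\big(\log|\chi(\gamma)|_v\big)^2,
\end{equation}
where \(|\cdot|_v\) is the usual absolute value under a fixed embedding \(\Qb\to\C\) above \(v\) \cite[\S8]{PrR}. The right side depends continuously on the eigenvalues. A uniform positive lower bound for the lengths of elements of infinite order therefore implies Margulis' conjecture.

\subsection{Heights}
Let \(\V=\Qb^\times\otimes_\Z\Q\), written additively, and let \([\alpha]\) be the class of \(\alpha\). Multiplicative independence is linear independence in \(\V\). The height induces a Galois-invariant norm on the \(\Q\)-vector space \(\V\).

Suppose \([\alpha]\ne0\). Dobrowolski \cite{Dob} proved that \(\mm(\alpha)\gg\delta([\Q(\alpha):\Q])\). Smyth \cite{Smyth} proved that \(\mm(\alpha)\ge\log1.32\) unless \(\alpha\) is conjugate to \(\alpha^{-1}\). We use the theorem of Amoroso and David \cite{AD} in the following explicit form.

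\begin{theorem}[Amoroso--Viada {\cite[Corollary 1.6]{AV}}]\label{AV}
If \(\alpha_1,\dots,\alpha_n\) are multiplicatively independent elements of a number field of degree at most \(D\), then
\[
\hh(\alpha_1)\cdots\hh(\alpha_n)\ge D^{-1}\big(1050\,n^5\log3D\big)^{-n^2(n+1)^2}.
\]
\end{theorem}

\subsection{Eigenvalues}
Let \(\gamma\in\Gamma\) be semisimple and let \(\alpha\) be an eigenvalue of \(\Ad\gamma\). It is a unit of degree at most \(|\Phi|\) over \(k\). For \(\sigma\in\Gal(\Qb/\Q)\), we have \(|\sigma\alpha|=1\) unless \(\sigma|_k\) is one of the \(r_1+2r_2\) embeddings belonging to \(V_0\). In that case \(\big|\log|\sigma\alpha|\big|\le\ell(\gamma)\). Averaging over \(\sigma\) gives
\begin{equation}\label{height}
\hh(\alpha)\le(r_1+2r_2)\,\ell(\gamma)/d,\qquad \mm(\alpha)\ll\ell(\gamma).
\end{equation}

Let \(W(\gamma)\subset\V\) be the span of the eigenvalues, and let \(\bS_\gamma\) be the identity component of the Zariski closure of \(\langle\gamma\rangle\) in \(\bG\). The roots generate the character group of \(\bT\). Evaluation at \(\gamma\) therefore gives an isomorphism \(X^*(\bS_\gamma)\otimes\Q\simeq W(\gamma)\) of \(\Gal(\Qb/k)\)-modules. In particular, \(W(\gamma)\ne0\) if \(\gamma\) has infinite order.

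\begin{proposition}\label{independent}
Let \(\gamma_1,\dots,\gamma_n\in\Gamma\) be semisimple, not necessarily distinct, and let \(\alpha_i\) be an eigenvalue of \(\Ad\gamma_i\). If the \(\alpha_i\) are multiplicatively independent, then
\[
\ell(\gamma_1)\cdots\ell(\gamma_n)\gg d^{\,n-1}(\log3d)^{-n^2(n+1)^2}.
\]
In particular, \(\ell(\gamma)\gg d^{1/2}(\log3d)^{-18}\gg1\) whenever \(\dim W(\gamma)\ge2\).
\end{proposition}

\begin{proof}
Apply Theorem~\ref{AV} with \(D=|\Phi|^nd\), and use \eqref{height}.
\end{proof}

\section{Passing between short geodesics and small units}

This section proves Theorem~\ref{A}. We first study one-dimensional tori over \(\R\) and over number fields, and then prove the two implications.

\subsection{One-dimensional tori}
Let \(\bG_0\) be the split adjoint \(\Q\)-group of type \(\Phi\), with a pinning. Diagram automorphisms act on \(\bG_0\) through the pinning. They commute with the Chevalley involution \(\vartheta\), which inverts the maximal torus.

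For a nonzero dominant cocharacter \(\lambda\), let \(\bS_\lambda\) be its image. We say that \(\lambda\) is \emph{split} (resp.\ \emph{compact}) in a real form \(\bH\) of \(\bG_0\) if the pair \((\bG_0,\bS_\lambda)\) has a real form \((\bH,\bS)\) with \(\bS\) split (resp.\ anisotropic). We use two standard facts about real forms; see \cite[Chapter X]{Helgason}, which also lists the Satake diagrams.
\begin{itemize}
\item[(S)] The cocharacter \(\lambda\) is split in \(\bH\) if and only if, after a diagram automorphism, it vanishes on the black vertices of the Satake diagram and takes equal values on vertices joined by an arrow.
\item[(C)] The Cartan involution of \(\bH\) is conjugate to \(\sigma\circ\Ad(z)\), where \(\sigma\) is a diagram automorphism with \(\sigma^2=1\), and \(z\) is a \(\sigma\)-fixed element of the maximal torus with \(z^2=1\).
\end{itemize}
In (C), every \(\lambda\) fixed by \(\sigma\) is compact in \(\bH\). All involutions of a connected Dynkin diagram are conjugate. Hence \(\lambda\) is compact in every real form if it is fixed by some diagram involution, or if the diagram has none.

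\begin{lemma}\label{local}
No \(\lambda\) is split in more than \(\rho\) of the absolutely simple factors of \(G\). Some \(\lambda\) is split in \(\rho\) of them and is compact in every real form of \(\bG_0\).
\end{lemma}

\begin{proof}
Let \(\varpi_i\) be the fundamental coweights, numbered as in Bourbaki. By (S), the cocharacters split in \(\SU(2n-1,1)\) are the multiples of \(\varpi_1+\varpi_{2n-1}\), and those split in \(\SO(2n-1,1)\), for \(n\ge5\), are the multiples of \(\varpi_1\). These are fixed by all diagram automorphisms. The first vertex is black for \(\SL_n(\mathbb H)\) and for \(\SO^*(2n)\). So no \(\lambda\) is split in both members of a pair in \eqref{pairs}, which proves the first assertion.

For the second, (S) gives the following table.
\[
\begin{array}{l|l|l}
\Phi&\lambda&\text{noncompact forms in which \(\lambda\) is not split}\\\hline
A_n&\varpi_1+\varpi_n&\SL_{(n+1)/2}(\mathbb H),\text{ for odd }n\ge3\\
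A_n,\ n\ge3\text{ odd}&\varpi_2+\varpi_{n-1}&\SU(n,1)\\
D_n,\ n\ge5&\varpi_1&\SO^*(2n)\\
D_n,\ n\ge5&\varpi_2&\SO(2n-1,1)\\
B_n\ (n\ge2),\ D_4,\ E_7,\ G_2&\varpi_1&\text{none}\\
C_n,\ n\ge3&\varpi_2&\text{none}\\
E_6&\varpi_1+\varpi_6&\text{none}\\
E_8&\varpi_8&\text{none}\\
F_4&\varpi_4&\text{none}
\end{array}
\]
For \(D_4\), recall that \(\SO^*(8)\) is locally isomorphic to \(\SO(6,2)\). Each listed \(\lambda\) is fixed by a diagram involution when there is one, so it is compact in every real form. When two rows apply, take the one which excludes fewer factors of \(G\).
\end{proof}

The next lemma adapts the method of Borel and Harder \cite{BH} to a group with a marked torus.

\begin{lemma}\label{global}
Let \(k'/k\) be a quadratic extension of number fields. For each real place \(v\) of \(k\), let \((\bH_v,\bS_v)\) be a real form of \((\bG_0,\bS_\lambda)\), with \(\bS_v\) split exactly when \(v\) splits in \(k'\). Then there is a \(k\)-form \((\bG,\bS)\) with these localizations, in which \(\bS\) is the norm-one torus of \(k'/k\).
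\end{lemma}

\begin{proof}
Forms of the pair are classified by \(H^1(\cdot,\bN)\), where \(\bN\) is the stabilizer of \(\bS_\lambda\) in \(\Aut\bG_0\). Let \(\bL\) be the centralizer of \(\bS_\lambda\) in \(\bG_0\), which is connected, and let \(E_\lambda\) be the group of diagram automorphisms fixing \(\lambda\). We claim that
\[
\bN=\bL\rtimes E,\qquad E=E_\lambda\times\langle\vartheta\rangle .
\]
Indeed, after multiplication by \(\vartheta\) if necessary, an element of \(\bN\) fixes \(\lambda\). Write it as \(\Ad(g)\sigma\), with \(\sigma\) a diagram automorphism. Then \(\sigma\lambda\) is dominant and conjugate to \(\lambda\), so \(\sigma\lambda=\lambda\) and \(g\in\bL\). Also \(E\cap\bL=1\), since \(\vartheta\) inverts \(\bS_\lambda\) and nontrivial diagram automorphisms are outer.

The class \(\xi_v\in H^1(k_v,\bN)\) of \((\bH_v,\bS_v)\) maps to the conjugacy class of an element \((\sigma_v,\epsilon_v)\in E\) of order at most two. Here \(\epsilon_v=1\) exactly when \(\bS_v\) is split. All involutions of \(E_\lambda\subset\Sym(3)\) are conjugate in \(E_\lambda\). Choose a homomorphism \(\Gal(\Qb/k)\to E_\lambda\), with image of order at most two, which is nontrivial at exactly those real places where \(\sigma_v\ne1\). Together with the character of \(k'/k\), it defines a cocycle \(\psi\colon\Gal(\Qb/k)\to E\subset\bN(\Q)\).

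The classes of \(\psi\) and \(\xi_v\) have the same image in \(H^1(k_v,E)\). So \(\xi_v\) comes from \(H^1(k_v,{}_\psi\bL)\), where \({}_\psi\bL\) is the twist of \(\bL\) \cite[I.5.5]{Serre}. Since \({}_\psi\bL\) is connected, the map
\[
H^1(k,{}_\psi\bL)\longrightarrow\prod_{v\text{ real}}H^1(k_v,{}_\psi\bL)
\]
is surjective \cite[Proposition 6.17]{PR}. We obtain a class in \(H^1(k,\bN)\) which localizes to every \(\xi_v\) and acts on \(\bS_\lambda\) through the character of \(k'/k\).
\end{proof}

\subsection{Reading the signature}\label{reading}
Let \(u\) be a unit of infinite order which is conjugate to \(u^{-1}\). Put \(\eta=u+u^{-1}\) and \(F=\Q(\eta)\). The conjugates of \(u\) are the roots of the polynomials \(x^2-\sigma(\eta)x+1\), for \(\sigma\colon F\to\C\). Such a polynomial has one root of absolute value greater than \(1\) if \(\sigma(\eta)\notin[-2,2]\), and none otherwise. That root is real exactly when \(\sigma(\eta)\) is real.

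Call a real place of a field containing \(\eta\) \emph{hyperbolic} if \(|\eta|>2\) there. Then \(u\) has signature \((s,t)\) if and only if \(F\) has \(s\) hyperbolic places and \(t\) complex places.

\medskip
The unit in the next proposition is essentially the one constructed in \cite[\S4]{FP}. What we add is the restriction on its signature.

\begin{proposition}\label{forward}
Suppose that \(d>r_1+2r_2\) and that \(\gamma\in\Gamma\) is semisimple with \(\dim W(\gamma)=1\). Then there is a unit \(u\) with signature in \(\Sigma(G)\) and \(\mm(u)\ll\ell(\gamma)\).
\end{proposition}

\begin{proof}
Some place is compact, so the one-dimensional torus \(\bS_\gamma\) is anisotropic. Its splitting field \(k'\) is quadratic over \(k\), and \(\Gal(\Qb/k)\) acts on \(W(\gamma)\) through the character of \(k'/k\). Choose an eigenvalue \(\alpha\) with \([\alpha]\ne0\). Put
\[
\beta=N_{k'(\alpha)/k'}(\alpha),\qquad u=\beta/\beta',
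\]
where \(\beta'\) is the conjugate of \(\beta\) over \(k\). Then \([u]=2j[\alpha]\) with \(j=[k'(\alpha):k']\le|\Phi|\). Thus \(u\) has infinite order, its conjugate over \(k\) is \(u^{-1}\), and \(k'=k(u)\). By \eqref{height},
\[
\mm(u)\le 2d\,\hh(u)=4jd\,\hh(\alpha)\ll\ell(\gamma).
\]

Let \((s,t)\) be the signature of \(u\), which is nonzero by Kronecker's theorem. Let \(F\subset k\) be as in \S\ref{reading}, and put \(e=[k:F]\). Each complex place of \(F\) lies below \(e\) complex places of \(k\), so \(et\le r_2\).

The pair \((\bG,\bS_\gamma)\) is a form of \((\bG_0,\bS_\lambda)\) for some \(\lambda\). At a hyperbolic place \(v\) of \(k\) the torus splits, so \(v\in V_0\) and \(\lambda\) is split in the corresponding factor of \(G\). By Lemma~\ref{local}, there are at most \(\rho\) such places. Counting the embeddings of \(k\) which send \(\eta\) outside \([-2,2]\) now gives
\[
e(s+2t)\le\rho+2r_2 .
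\]
If \(e\ge2\), the second alternative in \eqref{Sigma} holds. If \(e=1\), then \(t=r_2\) and the first one holds.
\end{proof}

The converse follows the plan of \cite{PT}, with Lemma~\ref{global} in place of explicit forms.

\begin{proposition}\label{backward}
For every neighborhood \(U\) of the identity in \(G\) there is \(\varepsilon>0\) with the following property. If an algebraic integer \(u\) has signature in \(\Sigma(G)\) and \(\mm(u)<\varepsilon\), then \(U\) contains an element of infinite order of an irreducible cocompact arithmetic lattice.
\end{proposition}

\begin{proof}
For small \(\varepsilon\), the theorems of Smyth and Dobrowolski show that \(u\) is a unit conjugate to \(u^{-1}\), of degree as large as we wish. Let \((s,t)\) be its signature, and let \(F\) be as in \S\ref{reading}.

We first find a field \(k\supset F\) with exactly \(r_2\) complex places and at most \(\rho\) hyperbolic places. Under the first alternative in \eqref{Sigma}, take \(k=F\). Under the second, take \(k=F(\sqrt b)\), where \(b\) is a nonsquare which is negative at exactly \(r_2-2t\) real places, as many of them as possible being hyperbolic. Then \(k\) has \(2t+(r_2-2t)=r_2\) complex places, and the number of its hyperbolic places is \(2\max(0,s-r_2+2t)\le\rho\). In both cases \(k\) has real places with \(|\eta|<2\). So \(k'=k(u)\) is quadratic over \(k\), and the real places which split in \(k'\) are the hyperbolic ones.

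Take \(\lambda\) as in the second assertion of Lemma~\ref{local}. Assign to the hyperbolic places distinct absolutely simple factors of \(G\) in which \(\lambda\) is split, each with a split torus. Assign the remaining absolutely simple factors to other real places, each with an anisotropic torus. At all remaining real places, of which there is at least one, take the compact form. These real pairs can be drawn from a finite list depending only on \(G\).

Lemma~\ref{global} gives a pair \((\bG,\bS)\) with \(\prod_{v\in V_0}\bG(k_v)^\circ\simeq G\). Let \(\gamma\in\bS(k)\) correspond to \(u\). The eigenvalues of \(\Ad\gamma\) are powers of \(u\), hence units, so \(\gamma\) stabilizes an \(\mathcal O_k\)-lattice in the Lie algebra. The elements of \(\bG(k)\cap G\) stabilizing this lattice form an irreducible cocompact arithmetic lattice \(\Gamma\).

For \(v\in V_0\), the \(v\)-component of \(\gamma\) is the image of a conjugate \(u_v\) of \(u\) under one of finitely many fixed continuous homomorphisms defined on \(\R^\times\), \(\C^\times\) or the unit circle. Given an integer \(Q\), Dirichlet's theorem provides \(1\le j\le Q^{r_1+r_2}\) such that every \(u_v^j\) has argument within \(2\pi/Q\) of \(0\). Moreover \(\big|\log|u_v^j|\big|\le Q^{r_1+r_2}\varepsilon\). Choosing first \(Q\) large and then \(\varepsilon\) small, we get \(\gamma^j\in U\). This element lies in \(\Gamma\) and has infinite order.
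\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If \(\mathrm L(s,t)\) fails for some \((s,t)\in\Sigma(G)\), then Margulis' conjecture fails by Proposition~\ref{backward}.

Conversely, suppose that Margulis' conjecture fails. Then there are lattices with semisimple elements \(\gamma\) of infinite order and \(\ell(\gamma)\to0\). Proposition~\ref{independent} with \(n=1\) shows that \(d\to\infty\), and with \(n=2\) that eventually \(\dim W(\gamma)=1\). Proposition~\ref{forward} then gives units with signatures in the finite set \(\Sigma(G)\) and \(\mm(u)\to0\).
\end{proof}

\section{Multiplicative independence of conjugates}

We now prove Theorems~\ref{B} and~\ref{C}. Both follow from Theorem~\ref{galois} below, for which we need a lemma on permutation groups.

\subsection{Primitive groups}
We use the following consequences of the classification of finite simple groups.
\begin{itemize}
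\item[(P1)] Let \(H\) be primitive of sufficiently large degree \(m\). Then either \(|H|\le m^{2\log_2m}\), or \(H\) is a \emph{Cameron group} \cite{Cameron,Maroti}. The latter means that \(\Alt(a)^b\le H\le\Sym(a)\wr\Sym(b)\), acting on \(b\)-tuples of \(e\)-element subsets of an \(a\)-element set, with \(a\ge5\) and \(1\le e\le a/2\). In that case \(m=\binom ae^b\) and the socle of \(H\) is \(\Alt(a)^b\).
\item[(P2)] A simple group \(S\) of Lie type and rank \(y\) which embeds in \(\Sym(m)\) has order \(m^{O(y)}\). Indeed \(|S|\le q^{O(y^2)}\), where \(q\) is the size of the field, while \(m\ge q^{cy}\) for an absolute \(c>0\) by \cite{LS}.
\item[(P3)] Every finite simple group \(S\) is generated by two elements, so \(|\Aut S|\le|S|^2\). If \(S\) is classical with natural module of dimension at least \(10\), then its automorphisms are induced by semilinear maps and the inverse transpose \cite[Chapter 2]{KL}.
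\end{itemize}

\begin{lemma}\label{group}
There is an absolute constant \(c_0\), and for each integer \(j\ge2\) a constant \(C_j\), with the following property. Let a finite group \(H\) act linearly on a \(\Q\)-vector space, and let \(\Delta\) be an orbit of \(m\ge2\) vectors on which \(H\) acts faithfully and primitively. Then at least one of the following holds.
\begin{enumerate}
\item The pointwise stabilizer of some two distinct points of \(\Delta\) has index at most \(C_j\,a(H)\,m\).
\item Some \(Y\subset\Delta\) spans a space of dimension at least \(2^j-1\) and has pointwise stabilizer of index at most \(m^{c_0j}\).
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded \(m\), (1) holds with a suitable \(C_j\). We therefore assume that \(m\) is large in terms of \(j\). We shall take for \(Y\) an orbit \(Ky\) of a subgroup \(K\le H\). It is fixed pointwise by \(H_y\cap C_H(K)\), so its pointwise stabilizer has index at most
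\begin{equation}\label{index}
m\,[H:C_H(K)]\ \le\ m\prod_i|x_i^H|\qquad\text{if }K=\langle x_1,x_2,\dots\rangle.
\end{equation}
Here \(x^H\) is the conjugacy class of \(x\). Note also that if \(x\) has prime order \(p\) and moves \(y\), then \(\langle x\rangle y\) spans a rational space of dimension at least \(p-1\).

Let \(N\) be a minimal normal subgroup of \(H\). It is transitive on \(\Delta\).

\smallskip\noindent\emph{Case 1: \(N\) is abelian.}
Then \(N\simeq\F_p^f\) is regular, \(m=p^f\), and each element of \(N\) has at most \(m\) conjugates. If \(p>2^j\), any subgroup \(K\le N\) of order \(p\) gives (2).

Otherwise \(f\ge2^j\), because \(m\) is large. Decompose \(y\in\Delta\) over \(\C\) as a sum of nonzero eigenvectors for distinct characters of \(N\). These characters generate the dual group, since \(N_y=1\). So \(2^j\) of them are linearly independent over \(\F_p\). By independence, there are \(x_1,\dots,x_j\in N\) on which these \(2^j\) characters take pairwise distinct tuples of values. Then \(y\) has nonzero components in at least \(2^j\) eigenspaces of \(K=\langle x_1,\dots,x_j\rangle\), so \(Ky\) spans a space of dimension at least \(2^j\). The index \eqref{index} is at most \(m^{j+1}\).

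\smallskip
In the remaining cases \(N=S^b\) with \(S\) nonabelian simple, and (P1) gives \(b\le(\log_2m)^2\). By (P2) there is an absolute \(c_1\ge1\) such that one of the next three cases applies.

\smallskip\noindent\emph{Case 2: \(|S|\le m^{c_1j}\).}
By Minkowski's theorem, the finite subgroups of \(\GL_{2^j}(\Q)\) have order at most some \(\mu_j\). Let \(K\) be the product of the first \(b'\) factors of \(N\), with \(b'\) minimal subject to \(|K|>\mu_j\). This is possible since \(|N|\ge m\).

The kernel of the action of \(K\) on an orbit \(Ky\) is a product of factors of \(N\). It is thus a normal subgroup of the transitive group \(N\) with a fixed point, and so it is trivial. Hence \(Ky\) spans a space of dimension greater than \(2^j\). Moreover
\[
[H:C_H(K)]\le(b\,|\Aut S|)^{b'}.
\]
If \(b'=1\), this is at most \(m^{2c_1j+1}\). If \(b'>1\), then \(|S|\) and \(b'\) are bounded in terms of \(j\), and it is at most \(m\). Thus (2) holds.

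\smallskip\noindent\emph{Case 3: \(S\) is classical, with natural module \(\F_q^f\) and \(f\ge2j+10\).}
For \(w\ge3\), a nontrivial complex representation of \(\SL_w(\F_q)\) has dimension at least \(q^{w-1}-1\). Indeed, the unipotent radical \(\F_q^{w-1}\) of the stabilizer of a line acts nontrivially, because its conjugates generate the group, and \(\SL_{w-1}(\F_q)\) permutes its nontrivial characters transitively.

Put \(w=\lfloor f/2\rfloor-1\). The matrix group covering \(S\) contains a standard copy of \(\SL_w(\F_q)\). It acts on a \(w\)-dimensional subspace in the linear case, and on a dual pair of totally singular \(w\)-dimensional subspaces otherwise, and it is trivial on a complement. Applying the previous paragraph to the permutation representation gives \(m\ge q^{w-1}\ge q^{f/4}\).

An elementary matrix \(x\) of this copy is unipotent, and \(x-1\) has rank at most two on \(\F_q^f\). By (P3), automorphisms of \(S\) preserve these properties. There are at most \(q^{4f}\) matrices of rank at most two. Viewing \(x\) in the first factor of \(N\), we get \(|x^H|\le bq^{4f}\le m^{17}\).

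Let \(\F_p\) be the prime field, and let \(K\) be the image of \(\SL_{j+1}(\F_p)\subset\SL_w(\F_q)\). It is generated by \(2j\) elementary matrices. If \(K\) moves \(y\), then \(Ky\) spans a nontrivial representation, of dimension at least \(p^j-1\ge2^j-1\). The index \eqref{index} is at most \(m^{34j+1}\). Thus (2) holds.

\smallskip\noindent\emph{Case 4: \(S=\Alt(a)\) and \(|S|>m^{c_1j}\).}
Here \(a\) is large in terms of \(j\). Fix a prime \(p\) with \(2^j<p<2^{j+1}\). If \(a^p\le m\), then a \(p\)-cycle in the first factor of \(N\) has at most \(ba^p\le m^2\) conjugates, and the group it generates gives (2).

If \(a^p>m\), then \(|H|\ge a!/2>m^{2\log_2m}\). So \(H\) is a Cameron group with this value of \(a\). The inequality \(\binom ae^b=m<a^p\) forces \(b<p\) and \(e\le p\). Consider the ordered pairs of points which differ in one coordinate only, and there by the exchange of one element. They form a nonempty \(H\)-invariant set of size at most \(mbea\le p^2a(H)m\). Thus (1) holds.
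\end{proof}

\subsection{The Galois action on lines}
For \([\alpha]\ne0\), let \(\Omega\) be the orbit of the line \(\Q[\alpha]\subset\V\) under \(\Gal(\Qb/\Q)\). Let \(F_\alpha\subset\Q(\alpha)\) be the fixed field of the stabilizer of this line, and put
\[
\omega(\alpha)=|\Omega|=[F_\alpha:\Q].
\]
Thus \(\omega(\alpha)\) counts the conjugates of \(\alpha\) up to pairwise multiplicative dependence. If \(F_\alpha\subset k\), then \(a(F_\alpha)\le a(k)\).

\begin{theorem}\label{galois}
Let \([\alpha]\neq0\) and \(\omega=\omega(\alpha)\). Then, with absolute implied constants,
\[
\mm(\alpha)\gg\Big(\frac{\omega}{a(F_\alpha)}\Big)^{1/2}(\log3\omega)^{-18}
\qquad\text{and}\qquad
\mm(\alpha)\gg\delta\big(a(F_\alpha)\big).
\]
\end{theorem}

\begin{proof}
We begin with a familiar reduction (compare \cite{Rausch}). Since the height is a Galois-invariant norm, an automorphism preserving \(\Q[\alpha]\) acts on it by \(\pm1\). The fixed field \(F'\subset\Q(\alpha)\) of the stabilizer of the vector \([\alpha]\) therefore has degree \(\omega\) or \(2\omega\). Put \(\beta=N_{\Q(\alpha)/F'}(\alpha)\). Then \([\beta]=[\Q(\alpha):F']\,[\alpha]\). So an automorphism fixes \(\beta\) if and only if it fixes \([\beta]\), and \(\Q(\beta)=F'\). It follows that
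\begin{equation}\label{beta}
\mm(\beta)=\mm(\alpha),\qquad\hh(\beta)\le\mm(\alpha)/\omega .
\end{equation}
If \(\omega=1\), then \(\beta\) has degree at most two and \(\mm(\alpha)\gg1\). Assume from now on that \(\omega\ge2\).

Let \(\Delta\subset\Omega\) be a block which is minimal among those of size \(m\ge2\); possibly \(\Delta=\Omega\). Its stabilizer has index \(\omega/m\) in \(\Gal(\Qb/\Q)\) and induces a primitive group \(H\) on \(\Delta\), with \(a(H)\le a(F_\alpha)\). For each line \(y\in\Delta\), choose a conjugate \(\beta_y\) of \(\beta\) whose class spans \(y\).

Suppose that \(Y\subset\Delta\) contains \(n\) linearly independent lines \(y_1,\dots,y_n\), and that its pointwise stabilizer has index \(I\) in \(H\). The automorphisms preserving each \(y_i\) act on the \([\beta_{y_i}]\) by signs. Hence the \(\beta_{y_i}\) generate a field of degree at most \(D=2^nI\omega/m\). Theorem~\ref{AV} and \eqref{beta} give
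\begin{equation}\label{key}
\big(\mm(\alpha)/\omega\big)^n\gg_n D^{-1}(\log3D)^{-n^2(n+1)^2}.
\end{equation}

The vector \([\beta_y]\) is determined by \(y\) up to sign. So \(y\mapsto[\beta_y]\otimes[\beta_y]\) is an equivariant injection \(\Delta\to\V\otimes\V\), and \(H\) acts linearly on the span of its image. Fix absolute integers \(j\ge2\) and \(n_0\) with
\[
n_0\ge3(c_0j+1),\qquad n_0^2\le2^j-1,
\]
and apply Lemma~\ref{group} to this image.

In case (1) of the lemma, use \eqref{key} with \(n=2\). We have both \(D\ll a(F_\alpha)\,\omega\) and \(D\le4\omega^2\). Hence
\[
\mm(\alpha)^2\gg\frac{\omega}{a(F_\alpha)}(\log3\omega)^{-36}.
\]
In case (2), the tensors attached to \(Y\) span a space of dimension at least \(n_0^2\), so \(Y\) contains \(n_0\) independent lines. Now \(D\le2^{n_0}\omega^{c_0j+1}\le2^{n_0}\omega^{n_0/3}\), and \eqref{key} gives
\[
\mm(\alpha)\gg\omega^{2/3}(\log3\omega)^{-n_0(n_0+1)^2}\gg\omega^{1/2}.
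\]
This proves the first inequality.

For the second, we may assume that \(\mm(\alpha)\le1\). The first inequality then gives \(\omega\ll a(F_\alpha)(\log3\omega)^{36}\), so \(\omega\ll a(F_\alpha)^2\). By Dobrowolski's theorem applied to \(\beta\),
\[
\mm(\alpha)=\mm(\beta)\gg\delta(2\omega)\gg\delta\big(a(F_\alpha)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{B} and~\ref{C}]
Theorem~\ref{C} follows from Theorem~\ref{galois}, since \(F_\alpha\subset\Q(\alpha)\) and \(\delta\) is nonincreasing.

For Theorem~\ref{B}, Proposition~\ref{independent} gives both bounds if \(\dim W(\gamma)\ge2\). Otherwise \(W(\gamma)=\Q[\alpha]\) for an eigenvalue \(\alpha\). This line is stable under \(\Gal(\Qb/k)\), so \(F_\alpha\subset k\). Hence \(\omega(\alpha)\le d\) and \(a(F_\alpha)\le a(k)\).

Consider the set of \(\sigma\in\Gal(\Qb/\Q)\) with \(|\sigma\alpha|\ne1\). It is nonempty by Kronecker's theorem, and membership depends only on the line \(\Q[\sigma\alpha]\). So its Haar measure is at least \(1/\omega(\alpha)\). Its measure is also at most \((r_1+2r_2)/d\), since \(\sigma|_k\) must belong to \(V_0\). Therefore \(\omega(\alpha)\gg d\). Both bounds now follow from Theorem~\ref{galois} and \eqref{height}.
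\end{proof}

\section{Rank of the bottom of the length spectrum}

It remains to prove Theorems~\ref{D} and~\ref{E}. We start with the upper bounds on the rank, and then construct the Salem numbers and the lattices.

\begin{proof}[Proof of Theorem~\ref{D}]
Let \(W\) be the sum of the spaces \(W(\gamma)\) over the elements considered. If \(c\) is small enough, Proposition~\ref{independent} gives \(w=\dim W\le n-1\). This is (1).

The group \(\Gal(\Qb/k)\) acts on \(W\) through a finite quotient \(E\). For \(v\in V_0\), let \(L_v\) be the linear form on \(W_\R=W\otimes\R\) induced by \(\log|\cdot|_v\). By \eqref{length},
\[
\ell(\gamma)^2=\sum_{v\in V_0}[k_v:\R]\,(L_v\otimes L_v)(q_\gamma),\qquad
q_\gamma=\sum_\chi[\chi(\gamma)]\otimes[\chi(\gamma)]\in(W\otimes W)^E .
\]
So the \(\Q\)-span of the numbers \(\ell(\gamma)^2\) has dimension at most
\[
\dim_\Q(W\otimes W)^E=\dim_\R\Hom_E(W_\R^*,W_\R)\le w^2 .
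\]
By Dirichlet's unit theorem, the forms \(\log|\sigma(\cdot)|\), for \(\sigma\in\Gal(\Qb/\Q)\), span \(W_\R^*\). Those above compact places vanish, and the others are \(E\)-translates of the \(L_v\). Thus \(W_\R^*\) is generated as an \(\R[E]\)-module by \(r_1+r_2\) elements. The dimension above is therefore also at most \((r_1+r_2)w\), which proves (2).
\end{proof}

Counting roots by sign changes is the basis of Salem's construction of his numbers \cite{Salem}. We do the counting on a curve, so as to control \(n\) numbers in the same field.

\begin{proposition}\label{salem}
Let \(n\ge2\). There are totally real fields \(k\subset\R\) of arbitrarily large degree \(d\), and multiplicatively independent Salem numbers \(\tau_1,\dots,\tau_n\), such that
\[
\Q(\tau_i+\tau_i^{-1})=k\qquad\text{and}\qquad\log\tau_i\ll d^{1-1/n}\qquad(1\le i\le n).
\]
\end{proposition}

\begin{proof}
Let \(L>n\) be large. Choose distinct primes \(p_1,\dots,p_n\in[L,2L]\) and put \(M=p_1\cdots p_n\). Choose \(1\le e_i<p_i\) with \(ie_iM/p_i\equiv1\pmod{p_i}\). Writing \(e=n^2\), we have
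\[
\sum_{i=1}^n\frac{ie_i}{p_i}=b+\frac1M\qquad\text{for an integer }0\le b<e .
\]
Let \(T_j\in\Z[x]\) be the monic polynomial with \(T_j(x+x^{-1})=x^j+x^{-j}\). Consider the curve
\begin{equation}\label{curve}
T_{p_i}(u_i)=t^i\qquad(1\le i\le n)
\end{equation}
and the polynomials
\[
g(t,u)=t^{e-b}\prod_{i=1}^nT_{e_i}(u_i),\qquad R(t)=2^{n+1}\prod_{j=1}^e(2et-2j+1).
\]
The coordinate ring of \eqref{curve} over \(\Z\) is free of rank \(M\) over \(\Z[t]\). The norm of \(g-R\) is
\[
P(t)=\prod_u\big(g(t,u)-R(t)\big)\in\Z[t],
\]
where \(u\) runs over the \(M\) solutions of \eqref{curve}, counted with multiplicity.

\smallskip\noindent\emph{Step 1: \(\pm P\) is monic of degree \(d=eM+1\).}
For \(t>2\), define \(y_i=y_i(t)>1\) by \(y_i+y_i^{-1}=t^i\). The solutions of \eqref{curve} are \(u_i=x_i+x_i^{-1}\) with \(x_i^{p_i}=y_i\). As \(t\to+\infty\), each of them satisfies \(|T_{e_i}(u_i)|\sim t^{ie_i/p_i}\), and so \(|g|\sim t^{e+1/M}\). Since \(R\) has degree \(e\), we get \(|P(t)|\sim t^{eM+1}\).

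\smallskip\noindent\emph{Step 2: \(P\) is irreducible, with all roots but one in \((0,1)\).}
Near \([0,1]\), the solutions of \eqref{curve} form \(M\) analytic branches \(u(t)\), with values in \((-2,2)^n\) for \(t\in[0,1]\). On each branch \(|g|\le2^n\). At the points \(t=0,1/e,\dots,1\), the values of \(R\) alternate in sign and have absolute value at least \(2^{n+1}\). So \(g-R\) has at least \(e\) zeros in \((0,1)\) on each branch, and \(P\) has at least \(d-1\) roots there, counted with multiplicity.

A nonconstant monic integer polynomial cannot have all its roots in \((0,1)\), as its constant term shows. Hence \(P\) is irreducible and has exactly one root \(\theta\) outside \((0,1)\). The field \(k=\Q(\theta)\) is totally real of degree \(d\).

The roots of \(P\) are simple. So for each root \(t_0\in(0,1)\), exactly one solution \(u\) of \eqref{curve} satisfies \(g(t_0,u)=R(t_0)\). By uniqueness it lies in \(\Q(t_0)^n\). By conjugation there is a unique such solution \((\eta_1,\dots,\eta_n)\) above \(\theta\), and it lies in \(k^n\). The \(\eta_i\) are algebraic integers by \eqref{curve}. Every embedding of \(k\) other than the identity sends them into \((-2,2)\).

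\smallskip\noindent\emph{Step 3: the size of the remaining solution.}
For \(t>2\), consider the branch \(u_i=y_i^{1/p_i}+y_i^{-1/p_i}\). For \(y>1\) and \(0<\kappa<1\) we have
\[
(y+y^{-1})^\kappa\le y^\kappa+y^{-\kappa}\le2(y+y^{-1})^\kappa .
\]
With \(A=2^{n+1}(2e)^e\), it follows that on this branch
\[
t^{e+1/M}\le g\le2^nt^{e+1/M},\qquad\text{while}\qquad 2^{n+1}t^e<R(t)<At^e .
\]
So \(g-R\) is negative at \(t=2^M\) and positive at \(t=A^M\). It vanishes in between, necessarily at \(\theta\). Thus
\[
2^M<\theta<A^M,\qquad\eta_i=\tau_i+\tau_i^{-1},\qquad\tau_i=y_i(\theta)^{1/p_i}>1 .
\]
Only the identity embedding of \(k\) sends \(\eta_i\) outside \((-2,2)\). So \(\Q(\eta_i)=k\), and \(\tau_i\) is a Salem number. Since \(M\le(2L)^n\),
\[
\log\tau_i\le\frac{nM\log A}{L}\ll d^{1-1/n}.
\]

\smallskip\noindent\emph{Step 4: independence.}
The group \(\Gal(\Qb/k)\) acts on \([\tau_i]\) through the character of the quadratic extension \(k(\tau_i)/k\). It suffices to show that these extensions are distinct.

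Suppose that \(k(\tau_i)=k(\tau_j)\) with \(i<j\), and put \(z=y_i(\theta)^j\,y_j(\theta)^{-i}\). This is a unit of degree at most \(2d\), and its conjugates other than \(z^{\pm1}\) lie on the unit circle. From
\[
\log y_i(\theta)=i\log\theta-\theta^{-2i}+O(\theta^{-4i})
\]
we get \(\log z\sim-j\theta^{-2i}\) as \(L\to\infty\). Hence \(0<\mm(z)\ll4^{-M}\). Since \(d\ll M\), this contradicts Dobrowolski's theorem for large \(L\).
\end{proof}

To place these numbers in a single lattice we twist a compact rational form, as in \cite{Borel}, while keeping track of a subalgebra of type \(A_1\). Let \(\mathfrak s_0\) be the Lie algebra of pure quaternions in \((-1,-1)_\Q\), with basis \(\mathbf i,\mathbf j,\mathbf{ij}\). Let \(\iota_0\) be conjugation by \(\mathbf i\).

\begin{lemma}\label{rational}
Let \(\mathfrak g\) be a noncompact absolutely simple real Lie algebra. There are a \(\Q\)-form \(\mathfrak u\) of its compact dual, an involution \(\iota\) of \(\mathfrak u\) defining \(\mathfrak g\), and an embedding \((\mathfrak s_0,\iota_0)\to(\mathfrak u,\iota)\).
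\end{lemma}

\begin{proof}
Let \(\mathfrak u\) be the fixed algebra of \(\vartheta\) composed with complex conjugation in \(\operatorname{Lie}(\bG_0)\otimes\Q(\sqrt{-1})\). Each simple root \(\chi\) gives a subalgebra \(\mathfrak s_\chi\simeq\mathfrak s_0\) of \(\mathfrak u\). The involution \(\iota=\sigma\circ\Ad(z)\) in (C) is rational and commutes with \(\vartheta\), so it preserves \(\mathfrak u\).

If \(\sigma=1\), choose a simple root with \(\chi(z)=-1\) and use \(\mathfrak s_\chi\). If \(\sigma\ne1\) and \(\Phi\ne A_2\), choose a simple root \(\chi\) which is neither equal nor adjacent to \(\sigma\chi\). Then \(\iota\) exchanges the commuting subalgebras \(\mathfrak s_\chi\) and \(\mathfrak s_{\sigma\chi}\). Identifying \(\mathfrak s_0\) with \(\mathfrak s_\chi\), we use the embedding \(x\mapsto x+\iota(\iota_0x)\). In the remaining case \(\mathfrak g=\mathfrak{sl}_3(\R)\), and we take \(\iota=\vartheta\) instead. It acts on any \(\mathfrak s_\chi\) by fixing one standard basis vector and negating the other two.
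\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Take \(k\) and the \(\tau_i\) from Proposition~\ref{salem}, and let \(v_0\) be the identity place. Complex conjugation at any other real place acts nontrivially on each of the quadratic extensions
\[
k(\sqrt{-1}),\ k(\tau_1),\ \dots,\ k(\tau_n).
\]
By Chebotarev's theorem, infinitely many primes of \(k\) are inert in all of them. Let \(B\) be the quaternion algebra over \(k\) ramified at the real places other than \(v_0\), and at one or two of these primes according to parity. All the above extensions embed in \(B\). In particular \(B\simeq(-1,-b)_k\), where \(b\) is negative at \(v_0\) and positive at the other real places.

The algebra \(B\) splits at an archimedean place and ramifies at a finite prime. By the theorem of Chinburg and Friedman \cite[Theorem 3.3]{CF}, each maximal order of such an algebra contains a conjugate of every quadratic \(\mathcal O_k\)-order in \(B\). So a single maximal order \(\mathcal O\) contains elements \(\beta_1,\dots,\beta_n\) of reduced norm one, where \(\beta_i\) has eigenvalues \(\tau_i^{\pm1}\).

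Suppose that \(G\) is absolutely simple. Let \(\mathfrak u=\mathfrak u^+\oplus\mathfrak u^-\) be the decomposition into eigenspaces of the involution in Lemma~\ref{rational}, and put
\[
\mathfrak g_k=(\mathfrak u^+\otimes k)\oplus\sqrt b\,(\mathfrak u^-\otimes k),\qquad\bG=\Aut(\mathfrak g_k)^\circ .
\]
Then \(\bG(k_{v_0})^\circ\simeq G\), and all other archimedean places are compact. The algebra \(\mathfrak g_k\) contains the span of \(\mathbf i,\sqrt b\,\mathbf j,\sqrt b\,\mathbf{ij}\), which is the Lie algebra of \(\SL_1(B)\). We obtain a \(k\)-homomorphism \(\phi\colon\SL_1(B)\to\bG\) with finite kernel.

The image of the norm-one group of \(\mathcal O\) stabilizes an \(\mathcal O_k\)-lattice in \(\mathfrak g_k\). It lies in \(G\), because \(\SL_2(\R)\) is connected. It is therefore contained in a cocompact arithmetic lattice with trace field \(k\). Put \(\gamma_i=\phi(\beta_i)\). The eigenvalues of \(\Ad\gamma_i\) are the numbers \(\tau_i^w\), where \(w\) runs over the weights of \(\mathfrak s_0\otimes\C\simeq\mathfrak{sl}_2(\C)\) on \(\mathfrak u\otimes\C\). These weights depend only on \(G\) and include \(2\). By \eqref{length}, \(\ell(\gamma_i)=c(G)\log\tau_i\ll d^{1-1/n}\).

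If \(G\) is complex, carry out this construction for a noncompact real form of \(G\), and extend scalars to \(k(\sqrt b)\). This field has degree \(2d\) and exactly one complex place, and the group is compact at all its real places. The same elements \(\gamma_i\) then have the required properties.

Finally, the unitary group of the hermitian form \(\sum_i\bar x_ix_i\) on \(B^n\) is \(\Sp_{2n}(\R)\) at \(v_0\) and is compact at the other archimedean places. The element \(\gamma=\operatorname{diag}(\beta_1,\dots,\beta_n)\) lies in its group of \(\mathcal O\)-points. The roots take the values \(\tau_i^{\pm2}\) and \(\tau_i^{\pm1}\tau_j^{\pm1}\), \(i\ne j\), on \(\gamma\). Hence its image in \(\PSp_{2n}(\R)\) satisfies \(\dim W(\gamma)=n\) and \(\ell(\gamma)\ll d^{1-1/n}\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. 513 (1999), 145--179.

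\bibitem{AD2} F. Amoroso and S. David, \emph{On the Galois group of lacunary polynomials}, Riv. Mat. Univ. Parma 13 (2022), 19--29.

\bibitem{AM} F. Amoroso and D. Masser, \emph{Lower bounds for the height in Galois extensions}, Bull. Lond. Math. Soc. 48 (2016), 1008--1012.

\bibitem{AV} F. Amoroso and E. Viada, \emph{Small points on rational subvarieties of tori}, Comment. Math. Helv. 87 (2012), 355--383.

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.

\bibitem{BH} A. Borel and G. Harder, \emph{Existence of discrete cocompact subgroups of reductive groups over local fields}, J. Reine Angew. Math. 298 (1978), 53--64.

\bibitem{Cameron} P. J. Cameron, \emph{Finite permutation groups and finite simple groups}, Bull. London Math. Soc. 13 (1981), 1--22.

\bibitem{CGL} Y. Chervonyi, S. Gukov and T. Luong, \emph{Breaking the high-degree barrier in Lehmer's problem with a human-AI discovery loop}, arXiv:2610.30277.

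\bibitem{CF} T. Chinburg and E. Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. 60 (1999), 33--44.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado and J. Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem{FP} M. Fr\k{a}czyk and L. L. Pham, \emph{Bottom of the length spectrum of arithmetic orbifolds}, arXiv:2207.02332.

\bibitem{Helgason} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

\bibitem{KL} P. Kleidman and M. Liebeck, \emph{The Subgroup Structure of the Finite Classical Groups}, Cambridge University Press, 1990.

\bibitem{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

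\bibitem{Margulis} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Maroti} A. Mar\'oti, \emph{On the orders of primitive groups}, J. Algebra 258 (2002), 631--640.

\bibitem{NR} W. D. Neumann and A. W. Reid, \emph{Arithmetic of hyperbolic manifolds}, in Topology '90, de Gruyter, 1992, 273--310.

\bibitem{PT} L. Pham and F. Thilmany, \emph{Arithmetic groups and the Lehmer conjecture}, arXiv:2005.13726.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{PrR} G. Prasad and A. Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES 109 (2009), 113--184.

\bibitem{Rausch} U. Rausch, \emph{On a theorem of Dobrowolski about the product of conjugate numbers}, Colloq. Math. 50 (1985), 137--142.

\bibitem{Salem} R. Salem, \emph{Power series with integral coefficients}, Duke Math. J. 12 (1945), 153--172.

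\bibitem{Serre} J.-P. Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem{Smyth} C. J. Smyth, \emph{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. 3 (1971), 169--175.

\bibitem{Sury} B. Sury, \emph{Arithmetic groups and Salem numbers}, Manuscripta Math. 75 (1992), 97--102.

\bibitem{VG} J.-L. Verger-Gaugry, \emph{A proof of the conjecture of Lehmer and of the conjecture of Schinzel--Zassenhaus}, arXiv:1709.03771.

\end{thebibliography}

\end{document}
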